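\documentclass[fontsize=11pt,toc=bib]{scrartcl}
\usepackage[a4paper,margin=80pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\Mat}{\mathsf{Mat}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Sk}{\mathsf{Sk}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\mA}{\mathsf{A}}
\newcommand{\mB}{\mathsf{B}}
\newcommand{\mZ}{\mathsf{Z}}

\begin{document}

\title{Generalized double affine Hecke algebras\\ of all ranks, their matrix embeddings,\\ and straight braids}
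\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We embed the rank $n$ generalized double affine Hecke algebras (GDAHA) of types $\tilde D_4,\tilde E_6,\tilde E_7,\tilde E_8$ into $\ell^n\times\ell^n$ matrices over Cherednik's algebra of $\GL_n$, where $\ell=2,3,4,6$ respectively. The embeddings are explicit, and they are faithful for all parameters over any commutative ring. In rank one the entries lie in a quantum $2$-torus, so this extends the $\tilde D_4$ and $\tilde E_6$ embeddings of Dal Martello and Mazzocco. Faithfulness rests on a basis of straight braids, which proves the algebraic PBW conjecture of Etingof, Gan and Oblomkov for the affine diagrams. The same spanning argument gives a case-free proof of the Brou\'e--Malle--Rouquier freeness theorem.
\end{abstract}

\begin{center}\small\textbf{\textsf{Keywords}}\hspace{.5em}Generalized double affine Hecke algebras, braid skein algebras, nonabelianization.\end{center}

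\tableofcontents

\section{Introduction}

Much of the theory of double affine Hecke algebras (DAHA) grows out of two facts: they have a PBW basis, and they act faithfully by explicit difference-reflection operators \cite{Ch,Sahi}. This paper establishes both facts for the generalized algebras of every affine type and every rank.

There are four star-shaped affine Dynkin diagrams $\tilde\D$. The numbers of vertices on their legs, node included, are
\[
(d_1,\dots,d_m)=(2,2,2,2),\ (3,3,3),\ (2,4,4),\ (2,3,6)\qquad\text{for}\qquad \D=D_4,\ E_6,\ E_7,\ E_8 .
\]
Put $\ell=d_m$. Fix a commutative ring $\kk$ and units $t,u_{kj}\in\kk^*$, and set
\begin{equation}\label{eq:param}
z=t-t^{-1},\qquad p_k(x)=\prod_{j=1}^{d_k}(x-u_{kj}),\qquad q=\prod_{k,j}u_{kj}^{\ell/d_k}.
\end{equation}
Throughout, $T_1,\dots,T_{n-1}$ satisfy the type $A$ braid relations and $T_i-T_i^{-1}=z$, and $J=T_1\cdots T_{n-1}T_{n-1}\cdots T_1$. The rank $n$ GDAHA $H_n^{\D}(u,t)$ of Etingof, Gan and Oblomkov \cite{EGO} is generated by the $T_i$ and by elements $U_1,\dots,U_m$ commuting with $T_2,\dots,T_{n-1}$, subject to
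\begin{gather}
[U_k,T_1U_kT_1]=0,\qquad [U_k,T_1^{-1}U_jT_1]=0\quad(k<j),\label{eq:Ubraid}\\
p_k(U_k)=0,\qquad U_1\cdots U_mJ=1.\label{eq:Uhecke}
\end{gather}
It deforms the group algebra of $S_n\ltimes G_\ell^n$, where $G_\ell=\ZZ_\ell\ltimes\ZZ^2$. For $n=1$ only \eqref{eq:Uhecke} remains, with $J=1$, and one recovers the algebras of Etingof, Oblomkov and Rains \cite{EOR}. For $\tilde D_4$ one recovers Sahi's DAHA of type $C^\vee C_n$.

In rank one, Mazzocco \cite{Maz} embedded the $\tilde D_4$ algebra into $2\times2$ matrices over a quantum torus. Dal Martello and Mazzocco \cite{DM} then used Fock--Goncharov coordinates to embed the universal $\tilde E_6$ algebra into $3\times3$ matrices over a quantum torus. They verify the relations by computer and deduce faithfulness from simplicity at generic parameters. These are the two diagrams with legs of equal length. We know of no such embedding for $\tilde E_7$ or $\tilde E_8$, nor for any of the types $\tilde E$ when $n>1$.

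In higher rank, the role of the quantum torus is played by the DAHA $\ddot H_n(q,t)$ of $\GL_n$. It is generated by the $T_i$ and by invertible $X,Y$ commuting with $T_2,\dots,T_{n-1}$, subject to
\begin{gather}
[X,T_1XT_1]=[Y,T_1^{-1}YT_1^{-1}]=0,\qquad T_1XT_1^{-1}Y=YT_1XT_1,\label{eq:XYbraid}\\
J\,XYX^{-1}Y^{-1}=q^{-1}.\notag
\end{gather}
Thus $\ddot H_1$ is the quantum $2$-torus $\mathbb T^2_q$ with $YX=qXY$. Our main result has no restriction on the type, the rank or the parameters.

\begin{theorem}\label{thm:main}
For every $\D$, every $n\geq1$, every $\kk$ and all $t,u_{kj}\in\kk^*$, there is an explicit embedding of $\kk$-algebras
\[
\rho\ :\ H_n^{\D}(u,t)\ \hookrightarrow\ \Mat_{\ell^n}\big(\ddot H_n(q,t)\big).
\]
For $\tilde E_7$ and $\tilde E_8$ it factors, for suitable parameters $u'$, through embeddings
\[
H_n^{E_7}(u,t)\hookrightarrow\Mat_{2^n}\big(H_n^{D_4}(u',t)\big),\qquad
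H_n^{E_8}(u,t)\hookrightarrow\Mat_{2^n}\big(H_n^{E_6}(u',t)\big).
\]
\end{theorem}

Taking $n=1$ and $\kk=\CC[u_{kj}^{\pm1}]$ embeds all four universal algebras into $\Mat_\ell(\mathbb T_q^2)$, with no fractional powers. Every specialization remains faithful, including those at roots of unity.

The proof passes through a basis theorem. For $n=1$ such a theorem is known \cite{EOR,ER}. For $n>1$, flatness over formal power series was proved in \cite{EGO}, where freeness over the ring of parameters is left as a conjecture.

\begin{theorem}\label{thm:PBW}
$H_n^{\D}(u,t)$ is a free $\kk$-module. It has a basis of braids, indexed by $S_n\ltimes G_\ell^n$, which does not depend on the parameters.
\end{theorem}

These braids are straight segments in $\CC^n$, on which $S_n\ltimes G_\ell^n$ acts as a crystallographic complex reflection group; see \cite{D} for this view of GDAHAs. The argument showing that they span also applies to finite complex reflection groups (Corollary~\ref{cor:BMR}). It gives a uniform proof of the freeness conjectured in \cite{BMR}, which had been established case by case; see \cite[\S2.2]{CCPP} for the history.

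\begin{corollary}\label{cor:main}
Let $\kk=\CC$ and $H=H_n^{\D}(u,t)$.
\begin{enumerate}
\item If $q$ is not a root of unity, $H$ acts faithfully on $\CC[x_1^{\pm1},\dots,x_n^{\pm1}]^{\oplus\ell^n}$ by matrix $q$-difference-reflection operators.
\item The Gelfand--Kirillov dimension of $H$ is $2n$, and $H$ satisfies a polynomial identity if and only if $q$ is a root of unity.
\item Theorem~\ref{thm:main} is false with any smaller size in place of $\ell^n$. For $n=1$, whatever the parameters, $H$ does not embed into matrices of size less than $\ell$ over any division algebra.
\end{enumerate}
\end{corollary}

The rational degeneration of (2) is proved in \cite[\S2]{EGO}. We do not describe the image of $\rho$ or the centre of $H$, and we do not treat non-affine stars.

The map $\rho$ is a form of nonabelianization \cite{FG,GMN,NY}. The closest earlier construction is that of Honda, Tian and Yuan \cite{HTY}, who use Floer theory to map the braid skein algebra of a closed surface to matrices over that of a spectral curve. Here we need Hecke relations at marked points, as well as injectivity, and we proceed by direct computation. Our formulae borrow Jimbo's $R$-matrix \cite{Jimbo} and Sklyanin's use of two boundary matrices \cite{Skl}. The treatment of $\tilde E_7$ and $\tilde E_8$ is modelled on partial abelianization \cite{KR} and on the orbifold points of \cite{CS}. An additive analogue in rank one is Crawley-Boevey's embedding of deformed preprojective algebras \cite{CB}.

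The plan of the paper is the following.

In Section~\ref{sec:skein}, we realize both sides of Theorem~\ref{thm:main} by braids on surfaces.

In Section~\ref{sec:straight}, we prove that straight braids span, and that any linear relation among them forces slow growth.

In Section~\ref{sec:spectral}, we construct $\rho$.

In Section~\ref{sec:faithful}, we show that the image of $\rho$ grows too fast for such a relation, and deduce the statements above. Appendix~\ref{app} contains the computation of leading terms used there.

\section{Braid skein algebras}\label{sec:skein}

Paths are composed from right to left, and boundaries are oriented with the surface on their left. A \emph{marked surface} is a connected oriented surface with finitely many marked points. Each marked point carries a polynomial $\prod_j(x-u_j)$ with $u_j\in\kk^*$, whose degree is the \emph{degree} of the point.

\begin{definition}
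The objects of the category $\Sk_n(S)$ are the $n$-point subsets of $S$ avoiding the marked points. Its morphisms are $\kk$-linear combinations of braids, modulo two local relations:
\begin{itemize}
\item $\tau-\tau^{-1}=z$, for each counterclockwise half-twist $\tau$ of two points;
\item $p(\lambda)=0$, for each counterclockwise meridian $\lambda$ of one point around a marked point with polynomial $p$.
\end{itemize}
\end{definition}

All objects are isomorphic, and we also write $\Sk_n(S)$ for their endomorphism algebra.

\begin{remark}\label{rmk:erase}
A marked point of degree one, with root $u$, can be erased if the roots at another marked point are multiplied by $u$. Indeed, join the two by an arc and rescale each braid by $u^k$, where $k$ is its intersection number with the arc.
\end{remark}

Let $S^\circ\subset S$ be a subsurface with a distinguished boundary circle. Place the first point on this circle, and the others in order on an arc leaving $S^\circ$ from it. Let $T_i$ be the half-twists along the arc, and regard loops in $S^\circ$ as braids of the first point. If $g$ is the boundary loop, then $T_1gT_1$ moves the second point around $S^\circ$, so
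\begin{equation}\label{eq:boundary}
T_1gT_1\ \text{ commutes with every loop in }S^\circ.
\end{equation}

For a disk $S^\circ$ with $k$ marked points, a \emph{standard system} is a free basis $U_1,\dots,U_k$ of the fundamental group consisting of conjugates of meridians, with $U_1\cdots U_k=g$. For a one-holed torus, a \emph{standard pair} is a free basis $(X,Y)$ with $XYX^{-1}Y^{-1}=g$. By the classical theorems of Artin and Nielsen, any two standard systems or pairs differ by a homeomorphism fixing the boundary. We use the following known facts.

\begin{enumerate}
\item[(F1)] The braid groups of these two surfaces are presented by the type $A$ braid relations, the commutation of the loops with $T_2,\dots,T_{n-1}$, and respectively \eqref{eq:Ubraid} or \eqref{eq:XYbraid} \cite{Bel}.
\item[(F2)] If $S$ is the sphere marked by $p_1,\dots,p_m$, then $\Sk_n(S)=H_n^\D(u,t)$ \cite[\S3.2]{EGO}. Here $U_1,\dots,U_{m-1}$ is a standard system for the complement of a disk around the last marked point.
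\item[(F3)] If $S$ is the torus with one marked point, carrying $x-q$, then $\Sk_n(S)=\ddot H_n(q,t)$, with $(X,Y)$ any standard pair \cite{MS}.
\item[(F4)] Put $X_1=X$, $Y_1=Y$, $X_{i+1}=T_iX_iT_i$ and $Y_{i+1}=T_i^{-1}Y_iT_i^{-1}$. The monomials $X_1^{\alpha_1}\cdots X_n^{\alpha_n}Y_1^{\beta_1}\cdots Y_n^{\beta_n}T_w$, for $\alpha,\beta\in\ZZ^n$ and $w\in S_n$, form a basis of $\ddot H_n(q,t)$ \cite{Ch}.
\end{enumerate}

\section{Straight braids}\label{sec:straight}

Let $W$ act on $V=\CC^n$, either as a finite unitary reflection group or as $S_n\ltimes G_\ell^n$. Let $W_0$ be its group of linear parts and $V^\circ$ the complement of the mirrors, on which $W$ acts freely. To each orbit of mirrors attach a monic polynomial $p$ with invertible constant term, of degree equal to the order of the pointwise stabilizer of a mirror in the orbit.

The \emph{Hecke category} is the linearized fundamental groupoid of $V^\circ/W$, modulo $p(\lambda)=0$ for the meridians $\lambda$ of the mirrors. A path in $V^\circ$ defines a morphism between the orbits of its endpoints. For $W=S_n\ltimes G_\ell^n$ this is the category in (F2), since $\CC/G_\ell$ is a sphere with cone points of orders $d_1,\dots,d_m$.

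\subsection{The spanning property}

We measure polygonal paths by adding the values of a function $N$ on their edge vectors. Two choices of $N$ are allowed.

The first is the Euclidean norm, for which every nonzero vector is called \emph{regular}.

The second, for $W=S_n\ltimes G_\ell^n$ with $(\ell,n)\neq(2,1)$, is the \emph{polyhedral gauge}
\[
N(v)=\max_{s\in W_0}\xi(sv),
\]
where $\xi$ is a generic real linear form. The forms $\xi\circ s$ are distinct and sum to zero. They also span the real dual of $V$: for $\ell>2$ the real representation $V$ is irreducible, and for $\ell=2$ it consists of two copies of an absolutely irreducible one of dimension $n\geq2$. Hence $N(v)>0$ for $v\ne0$. Now $v$ is called \emph{regular} if the maximum is attained only once. Non-regular vectors lie on finitely many real hyperplanes, the \emph{walls}.

In both cases $N$ is $W_0$-invariant and subadditive, and
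\begin{equation}\label{eq:strict}
N(v+sv)<2N(v)\qquad\text{for $v$ regular and $s\in W_0$ with $sv\neq v$.}
\end{equation}

Fix $x\in V^\circ$ such that the real hyperplanes spanned by $x$ and the individual mirrors are pairwise distinct, and none is parallel to a wall. This excludes only countably many hyperplanes of choices. For $a\in Wx$, the \emph{shadow} $\Sh(a)$ is the set of $y\in V^\circ$ such that the segment $[a,y]$ meets a mirror. If $y\notin\Sh(a)$, the segment defines the \emph{straight braid} $\sigma(a,y)$.

Call $y\in\Sh(a)$ \emph{simple} if $[a,y]$ meets just one mirror and $y-a$ is regular. Near a simple point the shadow is a real hyperplane. By the choice of $x$, the other points of $\Sh(a)$ lie locally in finitely many affine subspaces of real codimension two.

\begin{lemma}\label{lem:cross}
Let $y\in\Sh(a)$ be simple, and let $\sigma^\pm$ be obtained from $[a,y]$ by small detours on the two sides of the mirror. Then $\sigma^+$ is an invertible multiple of $\sigma^-$, plus a linear combination of paths from $Wx$ to $y$ of length less than $N(y-a)$.
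\end{lemma}
\begin{proof}
Put $v=y-a$. Let $o$ be the point where the segment meets the mirror, and $s$ the rotation by $2\pi/d$ generating its stabilizer. For $0<j<d$ and small $\varepsilon>0$, let $\gamma_j$ be the path with vertices
\[
s^ja,\qquad o-\varepsilon s^jv,\qquad o+\varepsilon v,\qquad y,
\]
where $s$ acts on vectors through its linear part. Let $\gamma_0$ and $\gamma_d$ be the two detours.

The first edges of these $d+1$ paths have the same image in $V^\circ/W$, and their last edges coincide. In between, $\gamma_j$ turns around the mirror by the angle $\pi-2\pi j/d$. So $\gamma_j=\lambda^{d-j}\gamma_d$ for a meridian $\lambda$, and $p(\lambda)\gamma_d=0$ is a linear relation in which $\gamma_0$ and $\gamma_d$ have invertible coefficients. For $0<j<d$, the length of $\gamma_j$ is $N(v)-\varepsilon\big(2N(v)-N(v+s^jv)\big)$, which is less than $N(v)$ by \eqref{eq:strict}.
\end{proof}

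The gain in length may be arbitrarily small, so we cannot argue by induction on length. We count instead the elements of the finite set
\[
A(y,L)=\{a\in Wx\ :\ N(y-a)<L\}.
\]

\begin{proposition}\label{prop:span}
Suppose that $y\in V^\circ$ lies outside $\Sh(a)$ for all $a\in A(y,L)$. Then every path from $Wx$ to $y$ of length less than $L$ is a linear combination of the $\sigma(a,y)$ with $a\in A(y,L)$.
\end{proposition}
\begin{proof}
We use induction on $|A(y,L)|$, for all $y$ and $L$ at once. If the set is empty, there is no such path.

Let $\gamma:[0,1]\to V^\circ$ be such a path. After a small perturbation with fixed endpoints, $\gamma$ meets the shadows $\Sh(a)$, $a\in A(y,L)$, at finitely many positive times, transversally and at simple points. Put
\[
A_\theta=A\big(\gamma(\theta),\,L-\mathrm{length}(\gamma|_{[\theta,1]})\big).
\]
By the triangle inequality, $A_\theta$ increases with $\theta$. Moreover $\gamma(0)\in A_0$ and $A_1=A(y,L)$.

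We claim that, for $\theta>0$ not a crossing time, $\gamma|_{[0,\theta]}$ is a combination of the $\sigma(a,\gamma(\theta))$ with $a\in A_\theta$. This is clear for small $\theta$, and it persists between crossing times.

Suppose that $a$ occurs in the combination just before $\gamma$ crosses $\Sh(a)$, and let $y'=\gamma(\theta')$ be a point just after the crossing. By Lemma~\ref{lem:cross}, the continuation of the straight braid from $a$ to $y'$ is a multiple of $\sigma(a,y')$ plus other paths. If $y'$ is close enough to the crossing, these have length less than $L'=N(y'-a)$. Now
\[
A(y',L')\subset A_{\theta'}\setminus\{a\}\subsetneq A(y,L).
\]
By the inductive hypothesis, these paths are combinations of the $\sigma(a',y')$ with $a'\in A_{\theta'}$. This proves the claim, and $\theta=1$ gives the proposition.
\end{proof}

\begin{corollary}\label{cor:BMR}
The generic Hecke algebra of a finite complex reflection group $W$ is free of rank $|W|$ over its ring of definition.
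\end{corollary}
\begin{proof}
Take the Euclidean norm, a generic $y$, and $L\to\infty$. The algebra is then spanned by the $|W|$ elements $\sigma(wx,y)\sigma(x,y)^{-1}$. Spanning by $|W|$ elements is known to imply freeness of rank $|W|$; see \cite[proof of Theorem 4.24]{BMR}.
\end{proof}

\subsection{Growth of quotients}

Now let $W=S_n\ltimes G_\ell^n=W_0\ltimes\Lambda$, with $\Lambda\cong\ZZ^{2n}$ and $(\ell,n)\neq(2,1)$. Let $N$ be the polyhedral gauge. It equals $\xi$ on the open convex cone
\[
\Ch=\{v\ :\ \xi(v)>\xi(sv)\text{ for all }s\in W_0\setminus\{1\}\},
\]
and each orbit of regular vectors meets $\Ch$ exactly once.

We choose $(x,y)$ generically, so that $y$ lies in no shadow, all vectors $y-a$ with $a\in Wx$ are regular, and the numbers $N(y-a)$ are pairwise distinct. The last condition can be met because $\xi$ is injective on $\Lambda$, so the affine functions $(x,y)\mapsto\xi(s(y-wx))$, for $(s,w)\in W_0\times W$, are pairwise distinct.

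A two-sided ideal of $H=H_n^\D(u,t)$ extends uniquely to an ideal of the Hecke category.

\begin{proposition}\label{prop:critical}
Let $\kk$ be a field and $I\subset H$ a two-sided ideal. If the straight braids $\sigma(a,y)$, $a\in Wx$, are linearly dependent modulo $I$, then $\GK H/I\leq2n-1$.
\end{proposition}
\begin{proof}
Up to the action of $W$, each straight braid is $\sigma(x',y')$ with $x'\in Wx$, $y'\in Wy$ and $y'-x'\in\Ch$. The pair $(x',y')$ is unique up to translation by $\Lambda$.

Let $\gamma$ be any path from $x'$ to $y'$ with all its edge vectors in $\Ch$. It has length $N(y'-x')$, and this survives small perturbations. Applying Lemma~\ref{lem:cross} at each crossing of $\Sh(x')$ gives
\begin{equation}\label{eq:monotone}
\gamma\in\kk^*\sigma(x',y')+(\text{span of shorter paths}).
\end{equation}

Take a nontrivial relation modulo $I$, and write its longest term as $\sigma(x_0,y_0)$ with $v_0=y_0-x_0\in\Ch$. This braid is congruent to a combination of shorter ones. Choose $c\in\Ch$ so large that $\Ch\cap(c-\Ch)$ contains a fundamental domain of $\Lambda$.

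Suppose that $y'-x'\in v_0+c+\Ch$. Translate the pair so that $x_0-x'\in\Ch\cap(c-\Ch)$; then $y'-y_0\in\Ch$. So there is a path $\gamma$ from $x'$ to $y'$, with edge vectors in $\Ch$, having $[x_0,y_0]$ as an edge. Replacing this edge by means of the relation shows that $\gamma$ is congruent modulo $I$ to a combination of shorter paths. By \eqref{eq:monotone}, so is $\sigma(x',y')$.

By Proposition~\ref{prop:span} and induction, the paths of length less than $L$ are therefore spanned modulo $I$ by the $\sigma(x',y')$ with
\[
N(y'-x')<L,\qquad y'-x'\in\Ch\setminus(v_0+c+\Ch).
\]
These vectors lie within a bounded distance of the walls. They belong to finitely many cosets of $\Lambda$, and each arises from a bounded number of straight braids. So there are $O(L^{2n-1})$ such braids. Since a word of length $k$ in the generators is a path of length $O(k)$, the bound follows.
\end{proof}

\section{GDAHAs from spectral surfaces}\label{sec:spectral}

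We build a surface out of $r\in\{2,3\}$ bands, closed by a cap at each end. The generators $T_i$ act along the bands and the $U_k$ act in the caps. We write $\bar\imath=r+1-i$.

\subsection{Bands}

Take $r$ horizontal rectangles, numbered $1,\dots,r$. For $\mathbf i\in\{1,\dots,r\}^n$, let $E_{\mathbf i}$ be the configuration whose $k$-th point lies on the core of band $i_k$, at abscissa $k$. We call $i_k$ the \emph{colour} of this point. Configurations that differ by sliding along the cores are identified.

If the bands lie in a marked surface $S$, the endomorphism algebra of $\bigoplus_{\mathbf i}E_{\mathbf i}$ is $\Mat_{r^n}(\Sk_n(S))$. We treat the $E_{\mathbf i}$ as basis vectors and write coefficients on their right. Define
\begin{equation}\label{eq:T}
T_kE_{\mathbf i}=\begin{cases}
E_{\mathbf i}\,\tau_k,& i_k=i_{k+1},\\
E_{\mathbf i'},& i_k>i_{k+1},\\
E_{\mathbf i'}+zE_{\mathbf i},& i_k<i_{k+1},
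\end{cases}
\end{equation}
where $\mathbf i'$ has $i_k$ and $i_{k+1}$ exchanged, and $\tau_k$ is the counterclockwise half-twist of the two points. These are the formulae for a Hecke module induced from a parabolic subalgebra, written in the basis of minimal coset representatives. Hence the $T_k$ satisfy the braid and quadratic relations.

\subsection{Caps and reflection equations}

A \emph{cap} is a marked surface with $r$ boundary intervals, the \emph{gates}, to which the left ends of the bands are glued. Gates $1$ and $r$ lie on the same boundary circle, called outer. For $r=2$ this is the whole boundary. For $r=3$ the cap is an annulus, with gate $2$ on the inner circle.

We draw band $r$ directly above band $1$. The boundary arc from gate $1$ to gate $r$ is then a short vertical segment, and we put the base point on it. In the annulus, we join the base point to gate $2$ by a horizontal segment. These segments turn paths between gates into based loops. If $\nu$ is the outer boundary loop, the boundary arc from gate $i$ to gate $\bar\imath$ becomes $1$ for $i=1$, $\nu$ for $i=r$, and $\nu^{-1}$ for the inner gate.

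An $r\times r$ matrix $K$ of linear combinations of loops acts on $\bigoplus E_{\mathbf i}$ through the first point: the entry $K_{ji}$ carries it from band $i$ to band $j$. We need five caps, each with a matrix. In (c) and (d), $p(x)=x^3-e_1x^2+e_2x-e_3$.

\begin{enumerate}
\item[(a)] \emph{The disk.} For $p(x)=x^2-sx+c$, take $K=\begin{pmatrix}0&-c\\1&s\end{pmatrix}$.

\item[(b)] \emph{The disk with two points of degree two.} Let $\alpha,\beta$ be a standard system, so that $\nu=\alpha\beta$, and let $p$ be the product of the two polynomials. Take $K=\begin{pmatrix}0&-\nu\\1&\alpha+\beta\end{pmatrix}$.

\item[(c)] \emph{The disk with one point of degree three}, at which $p(\nu^{-1})=0$. Take $K=\begin{pmatrix}0&-e_3\nu\\1&e_1-\nu^{-1}\end{pmatrix}$.

\item[(d)] \emph{The annulus.} With $G=-\nu\,p(\nu^{-1})$, take $K=\begin{pmatrix}0&0&-e_3\nu\\0&\nu^{-1}&1\\1&G&e_1-\nu^{-1}\end{pmatrix}$.

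\item[(e)] \emph{The one-holed torus}, with a standard pair $(X,Y)$. For $p_k(x)=x^2-s_kx+c_k$, take $K=K_2K_3$, where
\[
K_2=\begin{pmatrix}c_2XYX^{-1}&-c_2X\\(1-s_2Y+c_2Y^2)X^{-1}&s_2-c_2Y\end{pmatrix},\qquad
K_3=\begin{pmatrix}X&-p_3(X)Y^{-1}\\Y&Y(s_3-X)Y^{-1}\end{pmatrix}.
\]
\end{enumerate}

In every case
\begin{equation}\label{eq:shape}
K_{r1}=1,\qquad K_{1r}=-\kappa\nu\ \text{ with }\kappa\in\kk^*,\qquad K_{ji}=0\ \text{ for }j<\bar\imath .
\end{equation}
We put $h=K_{rr}$. For (e), multiplying out gives $\kappa=c_2c_3$ and
\begin{equation}\label{eq:htorus}
h=\big(s_3-X-c_3(1-s_2Y+c_2Y^2)X^{-1}\big)Y^{-1}.
\end{equation}

\begin{lemma}\label{lem:hecke}
In cases (a)--(d), $p(K)=0$. In case (e), $p_2(K_2)=p_3(K_3)=0$.
\end{lemma}
\begin{proof}
In (a), (c) and (d) the entries commute, and the characteristic polynomial is respectively $p$, $p(x)/(x-\nu^{-1})$ and $p$. In (b), the vector $v=E_2-E_1\alpha$ satisfies $KE_1=E_1\alpha+v$ and $Kv=v\beta$. In (e), the vector $v=E_1X+E_2Y$ forms a basis with either $E_1$ or $E_2$, and
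\[
K_3E_1=v,\qquad K_3v=s_3v-c_3E_1,\qquad K_2v=E_2,\qquad K_2E_2=s_2E_2-c_2v.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:RE}
In cases (a)--(d), $[K,T_1KT_1]=0$. In case (e),
\[
[K_2,T_1K_2T_1]=[K_3,T_1K_3T_1]=[K_2,T_1^{-1}K_3T_1]=0.
\]
\end{lemma}
\begin{proof}
Only the first two points move, so we may take $n=2$ and write $T=T_1$.

Identify each $E_{ij}$ with a configuration on the horizontal line through the base point. To do so, fill in the slit between bands $1$ and $r$ and move their points vertically onto the line. Points on the inner band of the annulus slide out through its gate, so they end up on the left, in reversed order. From now on, loops act on the left point of the line and $\tau$ is the half-twist. Put $\nu_2=\tau\nu\tau$. For $i<j$,
\[
TE_{ii}=E_{ii}\tau,\qquad TE_{ji}=E_{ij}\theta^{-1},\qquad TE_{ij}=E_{ji}\theta+zE_{ij},
\]
where $\theta=\tau$ for $(i,j)=(1,r)$ and $\theta=1$ otherwise. Moreover $KE_{ij}=\sum_kE_{kj}K_{ki}$ for all $i,j$, except that $\nu$ becomes $\nu_2$ when $j$ is the inner colour. It follows that a vector $w=\sum E_{ij}w_{ij}$ satisfies $Tw=w\tau$ if and only if
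\begin{equation}\label{eq:crit}
[w_{ii},\tau]=0\quad\text{for all }i,\qquad \theta w_{ij}=w_{ji}\tau\quad\text{for }i<j.
\end{equation}

We also use two observations on a commutator $\Delta=[P,Q]$. If $P$ satisfies a monic quadratic equation, then $\ker\Delta$ is $P$-stable. If $P$ satisfies a monic cubic one and $v,Pv\in\ker\Delta$, then $P^2v\in\ker\Delta$. Both follow by expanding $[p(P),Q]=0$.

\emph{Cases (a)--(d).} Let $\Delta=[K,TKT]=[KTK,T]$, whose kernel is $T$-stable. From $KE_{1j}=E_{rj}$ we get $TKT\,E_{i1}=E_{ir}$ for all $i$. Hence $\Delta$ kills every $E_{i1}$, and so every $E_{1i}$.

Next, $\Delta E_{rr}=0$ means that $w=KTK\,E_{rr}$ satisfies \eqref{eq:crit}. Setting $G=0$ when $r=2$, we have
\[
w_{11}=\kappa^2\nu\tau\nu,\qquad w_{1r}=-\kappa\nu\tau h,\qquad w_{r1}=-\kappa h\tau\nu,\qquad w_{rr}=h\tau h-z\kappa\nu+zG .
\]
For the annulus, the remaining coefficients are
\[
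w_{12}=-\kappa\nu_2,\quad w_{21}=-\kappa\tau\nu,\quad w_{22}=1,\quad w_{23}=e_1\tau-\tau^{-1}\nu^{-1},\quad w_{32}=e_1-\nu_2^{-1}.
\]
By \eqref{eq:boundary}, $\nu_2$ commutes with $\nu$ and $h$. This gives all of \eqref{eq:crit} except the condition on $w_{rr}$, which is trivial in case (a). In case (b), put $f=\alpha\tau^{-1}\beta$. Then \eqref{eq:Ubraid} gives $\beta\tau\alpha=\tau f\tau$, so
\[
w_{rr}=\alpha\tau\alpha+\beta\tau\beta+(f+\tau f\tau).
\]
The first two terms commute with $\tau$ by \eqref{eq:Ubraid}, and the bracket does because $\tau^2=1+z\tau$. In cases (c) and (d), using $G=-\nu\,p(\nu^{-1})$,
\[
w_{rr}=(e_1-\nu^{-1})(e_1-\nu_2^{-1})\,\tau-ze_2,
\]
and symmetric functions of $\nu,\nu_2$ commute with $\tau$.

This finishes the case $r=2$. For $r=3$, the cubic observation with $v=E_{13}$ gives $\Delta E_{23}=0$, and hence $\Delta E_{32}=0$. With $v=E_{12}$ it then gives $\Delta E_{22}=0$.

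\emph{Case (e).} Put $w'=TK_3E_{11}=E_{11}\tau X+E_{12}\tau^{-1}Y$ and
\[
w=K_3w'=E_{11}X\tau X+E_{21}Y\tau X+E_{12}X\tau^{-1}Y+E_{22}Y\tau^{-1}Y.
\]
For this vector, \eqref{eq:crit} is precisely \eqref{eq:XYbraid}, so $Tw=w\tau$. From $K_2K_3E_{1j}=E_{2j}$ we obtain
\[
TK_2w=K_3E_{12},\qquad K_2TK_2w=E_{22},\qquad TK_2T^{-1}w'=E_{12}\tau^{-1}.
\]
Therefore $[K_3,TK_3T]$ kills $E_{11}$; $[K_2,TK_2T]$ kills $w$; and $[K_3,TK_2T^{-1}]$ kills $w'$. The three kernels are stable under $\{T,K_3\}$, $\{T,K_2\}$ and $\{K_3,TK_2T^{-1}\}$ respectively. So the second contains $E_{22}$, and the third contains $E_{12}$ and $E_{11}$. Since $(K_3)_{21}$ and $(K_2)_{12}$ are invertible, each kernel contains all four basis vectors.
\end{proof}

\subsection{Gluing}\label{sec:glue}

A cap can also be attached at the right ends of the bands, after rotating it by $\pi$ and joining its gate $i$ to band $\bar\imath$. Its matrix $K'$ then acts on the last point. Formula \eqref{eq:T} is unchanged when both positions and colours are reversed, so Lemma~\ref{lem:RE} gives $[K',T_{n-1}K'T_{n-1}]=0$.

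Choose the caps as in the following table. The right cap has polynomial $p_1$. The left cap has polynomial $p_2$, or $p_2$ and $p_3$ in case (e).
\[
\begin{array}{c|c|c|c|l}
\D&r&\text{left cap}&\text{right cap}&\text{resulting surface }S\\\hline
D_4&2&\text{(e)}&\text{(a)}&\text{torus, degrees }(1,1)\\
E_6&3&\text{(d)}&\text{(d)}&\text{torus, degrees }(1,1,1)\\
E_7&2&\text{(b)}&\text{(a)}&\text{sphere, degrees }(2,2,2,2)\\
E_8&2&\text{(c)}&\text{(a)}&\text{sphere, degrees }(3,3,3)
\end{array}
\]
The surface $S$ is obtained as follows. The union of caps and bands has $r$ boundary circles. The $i$-th one runs through the left cap from band $i$ to band $\bar\imath$, along the lower edge of band $\bar\imath$, through the right cap, and back along the upper edge of band $i$. Fill it with a disk, the $i$-th \emph{face}. The genus of $S$ is read off from the Euler characteristic.

Split the roots of $p_m$ into $r$ groups of size $\ell/r$. In the $i$-th face, place a marked point whose roots are those of the $i$-th group multiplied by $\kappa_i$. Here $\kappa_r=\kappa\kappa'$ is the product of the constants \eqref{eq:shape} of the two caps, and $\kappa_i=1$ for $i<r$.

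\begin{proposition}\label{prop:hom}
Let $R=T_{n-1}\cdots T_1$. Formula \eqref{eq:T} and the assignments
\[
U_1\mapsto R^{-1}K'R,\qquad U_2\mapsto K\quad(m=3),\qquad U_2\mapsto K_2,\ \ U_3\mapsto K_3\quad(m=4)
\]
define a homomorphism $H_n^\D(u,t)\to\Mat_{r^n}(\Sk_n(S))$.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:hecke} gives $p_k(U_k)=0$ for $k<m$.

For the braid relations, let $n\geq2$. The left matrices commute with $T_2,\dots,T_{n-1}$ and with $K'$, and $K'$ commutes with $T_1,\dots,T_{n-2}$. Since $RT_{i+1}=T_iR$, the element $U_1$ commutes with $T_2,\dots,T_{n-1}$. The element $T_1U_1T_1^{-1}$ involves only $K'$ and $T_2,\dots,T_{n-1}$, so it commutes with $U_2,\dots,U_{m-1}$. Conjugation by $T_{n-2}\cdots T_1R$ takes $(U_1,T_1)$ to $(K',T_{n-1})$. Together with Lemma~\ref{lem:RE}, this proves \eqref{eq:Ubraid} for indices less than $m$.

Define $U_m$ by the last relation in \eqref{eq:Uhecke}. By (F1) and (F2), the braid relations involving $U_m$ follow from the others. It remains to prove $p_m(U_m)=0$. We have
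\[
U_m^{-1}=T_1\cdots T_{n-1}\,K'\,T_{n-1}\cdots T_1\,K .
\]
Apply this to $E_{\mathbf i}$ with $i_1=i$, and follow the colour in the position that travels from $1$ to $n$ and back. After $K$ it is at least $\bar\imath$. By \eqref{eq:T}, it cannot decrease on the way to the right. After $K'$ it is at most $i$, and it cannot increase on the way to the left. So $U_m^{-1}$ is block triangular with respect to the first colour.

A diagonal block uses only the antidiagonal entries of $K$ and $K'$, and none of the terms $zE_{\mathbf i}$. The first point then follows the boundary arcs of the two caps. It passes below the points on band $\bar\imath$ and returns above those on band $i$, so it runs along the $i$-th boundary circle. The $i$-th diagonal block is therefore $\kappa_i\lambda_i^{-1}$, with $\lambda_i$ a meridian of the marked point in the $i$-th face. By the choice of roots at these points, $p_m(U_m)=0$.
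\end{proof}

For $\tilde D_4$ and $\tilde E_6$, we merge the marked points into the first face by Remark~\ref{rmk:erase}. The resulting root is $\kappa\kappa'\prod_ju_{mj}=q$, so $\Sk_n(S)=\ddot H_n(q,t)$. This defines $\rho$.

For $\tilde E_7$ and $\tilde E_8$, the algebra $\Sk_n(S)$ is $H_n^{D_4}(u',t)$ and $H_n^{E_6}(u',t)$ respectively. With $c_k=\prod_ju_{kj}$, the product of all the parameters $u'$ is respectively
\[
c_2\cdot c_1^2c_3=q,\qquad c_2^{-1}\cdot(c_1c_2)^3c_3=q.
\]
We define $\rho$ by composing with the map already constructed for that type. The matrix size is $\ell^n$ in all four cases.

\section{Faithfulness}\label{sec:faithful}

\subsection{The one-point matrices}

Write $E_i$ for $E_{(i,1,\dots,1)}$. By \eqref{eq:T}, $R$ carries $E_i$ to $E_{(1,\dots,1,i)}$, with the first point passing below the others when $i=1$. So $U_1,\dots,U_{m-1}$ preserve $E_1\oplus\dots\oplus E_r$.

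Let $S^\circ$ be the complement of a disk containing the first face and the points $2,\dots,n$, and let $g$ be its boundary loop. On $E_1\oplus\dots\oplus E_r$, the $U_k$ act by matrices of loops in $S^\circ$ which do not depend on $n$. Let $\mB$, $\mA$ and $\mZ=\mB\mA$ be the matrices of $U_1$, $U_2\cdots U_{m-1}$ and $U_1\cdots U_{m-1}$. We identify the bands through the left cap. Then $\mA=K$, and $\mZ$ is upper triangular with $\mZ E_1=E_1g$.

For $r=2$, writing $p_1(x)=x^2-sx+c$,
\begin{equation}\label{eq:two}
\mA=\begin{pmatrix}0&-\kappa\nu\\1&h\end{pmatrix},\qquad
\mB=\begin{pmatrix}s&g\\-cg^{-1}&0\end{pmatrix},\qquad
\mZ=\begin{pmatrix}g&g(h-s\kappa\delta^{-1})\\0&c\kappa\delta^{-1}\end{pmatrix}.
\end{equation}
Here $\delta=\nu^{-1}g$ is a meridian of the point in the second face. For $\tilde D_4$ it is a scalar, and we keep the standard pair $(X,Y)$ of the cap. For $\tilde E_7$ and $\tilde E_8$ we identify $\Sk_n(S)$ with a GDAHA by the standard systems
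\begin{equation}\label{eq:systems}
(U_1,U_2,U_3)=(\alpha,\beta,\delta),\qquad (U_1,U_2)=(\nu,\delta).
\end{equation}

For $\tilde E_6$, use primes for the right cap. Put $Y=\nu^{-1}$, and let $X$ be the loop that goes out along band $2$ and returns along band $1$. Then
\begin{equation}\label{eq:three}
\mA=\begin{pmatrix}0&0&-e_3Y^{-1}\\0&Y&1\\1&G&e_1-Y\end{pmatrix},\qquad
\mB=\begin{pmatrix}e_1'-\nu'^{-1}&G'X&g\\X^{-1}&X^{-1}\nu'^{-1}X&0\\-e_3'g^{-1}\nu'&0&0\end{pmatrix}.
\end{equation}
The last two diagonal entries of $\mZ$ are invertible scalars,
\[
\zeta_2=X^{-1}\nu'^{-1}XY,\qquad \zeta_3=e_3e_3'\,g^{-1}\nu'Y^{-1}.
\]
So, up to units, $\nu'=XYX^{-1}$ and $g=XYX^{-1}Y^{-1}$. Thus $(X,Y)$ is a standard pair.

\begin{remark}
For $n=1$, formulae \eqref{eq:two}--\eqref{eq:three} are the whole embedding. For instance, the $6\times6$ matrices for $\tilde E_8$ are obtained from \eqref{eq:two} and cap (c) by substituting the matrices $\mB$ and $\mB\mA$ of \eqref{eq:three} for $\nu$ and $g$.
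\end{remark}

\subsection{Growth of the image}

Grade the group algebra of the free group on $X,Y$ by $(\deg_X,\deg_Y)\in\ZZ^2$, ordered lexicographically. The algebra $\ddot H_n$ has the same grading, with the $T_i$ in degree zero. We write $f\sim w$, and call $w$ the \emph{leading word} of $f$, if the top component of $f$ is a unit multiple of the word $w$.

\begin{lemma}\label{lem:words}
There are two elements of $H_n^\D(u,t)$ which, under $\rho$, preserve the first summand $E_{(1,\dots,1)}$ and act on it by combinations of words in $X,Y$ with the following leading words:
\[
\begin{array}{c|c|c|c}
D_4&E_7&E_6&E_8\\\hline
X,\quad w&wX,\quad wXw&XY,\quad XY^2&XYw',\quad XYw'^2
\end{array}
\]
Here $w=X^2Y^{-1}X^{-1}$ and $w'=YXY$.
\end{lemma}

The proof is in Appendix~\ref{app}. The leading coefficients are units, so they survive every specialization.

\begin{proposition}\label{prop:growth}
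If $\kk$ is a field, then $\GK\rho\big(H_n^\D(u,t)\big)\geq2n$.
\end{proposition}
\begin{proof}
If $(a,b)$ is a standard pair, so are $(ab,b)$, $(a,ba)$ and $(ab,a^{-1})$. Starting from $(X,Y)$, we obtain the standard pairs
\begin{gather*}
(XY,X^{-1}),\quad (w^{-1},X^{-1}),\quad (w^{-1},(wX)^{-1}),\quad ((wXw)^{-1},(wX)^{-1}),\\
(XY,Y),\quad (XY^2,(XY)^{-1}),\quad (XY,w'),\quad (XYw',w'),\quad (XYw'^2,(XYw')^{-1}).
\end{gather*}
So in each type the two leading words are $\tilde X^{\epsilon}$ and $\tilde Y^{\eta}$, for a standard pair $(\tilde X,\tilde Y)$ and signs $\epsilon,\eta$.

The elements of the image of $\rho$ that preserve the first summand form a subalgebra. Its action on that summand is a subalgebra $\mathcal B\subset\ddot H_n$, which contains the $T_i$ and two elements $f_1\sim\tilde X^\epsilon$ and $f_2\sim\tilde Y^\eta$. By (F3) and (F4), the monomials
\[
\tilde X_1^{\epsilon\alpha_1}\cdots\tilde X_n^{\epsilon\alpha_n}\,\tilde Y_1^{\eta\beta_1}\cdots\tilde Y_n^{\eta\beta_n},\qquad 0\leq\alpha_i,\beta_i<k,
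\]
are linearly independent. They are words of length $O(k)$ in $T_i^{\pm1}$, $\tilde X^\epsilon$ and $\tilde Y^\eta$. The same words in $T_i^{\pm1},f_1,f_2$ have these monomials as their top components. They therefore give $k^{2n}$ linearly independent elements of $\mathcal B$, and $\GK\mathcal B\geq2n$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:PBW}]
By Proposition~\ref{prop:span}, the braids $b_w=\sigma(wx,y)\sigma(x,y)^{-1}$, $w\in W$, span $H_n^\D(u,t)$. Both theorems follow once the $\rho(b_w)$ are shown to be linearly independent.

Assume $(\ell,n)\neq(2,1)$. Over a field, a linear relation would give $\GK\rho(H_n^\D)\leq2n-1$, by Proposition~\ref{prop:critical} with $I=\ker\rho$. This contradicts Proposition~\ref{prop:growth}.

For arbitrary $\kk$, the target of $\rho$ is a free module by (F4), and the construction commutes with base change. So any finite set of the $\rho(b_w)$ is independent modulo every maximal ideal. The maximal minors of its coordinate matrix then generate the unit ideal, and the set is independent over $\kk$.

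Finally let $(\ell,n)=(2,1)$, and use the Euclidean norm in Proposition~\ref{prop:span}. The parameter $t$ plays no role in rank one, so take $t=1$. Then $H_2^{D_4}=S_2\ltimes(H_1^{D_4})^{\otimes2}$ and $\ddot H_2=S_2\ltimes\ddot H_1^{\otimes2}$, and the rank two map restricts to $\rho\otimes1$ on the first factor. Choose generic base points $(x,x_2)$ and $(y,y_2)$ in $\CC^2$. The straight braid from $(a,x_2)$ to $(y,y_2)$ is $\sigma(a,y)\otimes\sigma(x_2,y_2)$. Hence a relation in rank one would give a relation in rank two, which has been excluded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Recall from \cite{Ch} that $\ddot H_n(q,t)$ embeds into the algebra
\[
\CC(x_1,\dots,x_n)\rtimes(S_n\ltimes\ZZ^n)
\]
of $q$-difference-reflection operators. If $q$ is not a root of unity, $\ddot H_n(q,t)$ acts faithfully on Laurent polynomials. Composing with $\rho$ gives (1).

There are $O(L^{2n})$ straight braids of length less than $L$, so Propositions~\ref{prop:span} and~\ref{prop:growth} give $\GK H=2n$. If $q$ is a root of unity, the algebra displayed above is finite over its centre, so $H$ is PI. Conversely, a multilinear identity of $H$ passes to $\mathcal B$, and from there to the algebra generated by the top components $T_i,\tilde X^\epsilon,\tilde Y^\eta$. In this algebra, $(\tilde X_1\cdots\tilde X_n)^\epsilon$ and $\tilde Y^\eta$ generate a quantum plane with parameter $q^{\pm1}$. Such a plane is PI only if $q$ is a root of unity. This proves (2).

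For (3), take $t=1$ and $p_k=x^{d_k}-1$, so that $q=1$. Then $H=\CC[W]$ has irreducible representations of dimension $n!\,\ell^n$. On the other hand, $\Mat_k(\CC[S_n\ltimes\ZZ^{2n}])$ embeds into matrices of size $n!\,k$ over a commutative ring. By the Amitsur--Levitzki theorem, an embedding of $H$ into it requires $k\geq\ell^n$.

Now let $n=1$, with arbitrary parameters. Appendix~\ref{app} shows that the product of $\ell-1$ of the factors $U_m^{-1}-u_{mj}^{-1}$ has nonzero image. The omitted root is arbitrary, since the grouping of roots in Section~\ref{sec:glue} is. So the minimal polynomial of $U_m$ is $p_m$. A matrix of size $k$ over a division algebra with a split minimal polynomial of degree $\ell$ has a strictly increasing chain of $\ell$ nonzero kernels. Hence $k\geq\ell$.
\end{proof}

\appendix

\section{The leading words}\label{app}

We prove Lemma~\ref{lem:words}. Here \emph{degree} means degree in $X$, dots stand for terms of lower degree, and degree bounds for matrices are entrywise.

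For $\tilde D_4$ and $\tilde E_6$, the matrix $\mZ$ has diagonal $(g,\zeta_2,\dots,\zeta_r)$ with $\zeta_i\in\kk^*$, and $g$ is a unit multiple of $XYX^{-1}Y^{-1}$. Put $\pi(x)=\prod_{i\geq2}(x-\zeta_i)$. All rows of $\pi(\mZ)$ vanish except the first, which we call $\psi$. It satisfies $\psi\mZ=g\psi$. For any word $F$ in the one-point matrices,
\[
\mZ^{-k}\pi(\mZ)FE_1=E_1\,(g^{-k}\psi FE_1).
\]
So it suffices to obtain the required words, up to a power of $g$ on the left, as leading words of elements $\psi FE_1$.

\subsection{Type \texorpdfstring{$\tilde D_4$}{D4}}

By \eqref{eq:htorus} and \eqref{eq:two}, $\psi=(g-\zeta_2,\ -gXY^{-1}+\cdots)$. Hence
\[
\psi K_3E_1=-\zeta_2X+\cdots\sim X,\qquad \psi\mB E_1\sim gXY^{-1}g^{-1}\sim gw.
\]

\subsection{Type \texorpdfstring{$\tilde E_6$}{E6}}

Put $P=G'X$. Since $G'\sim\nu'$, we have $P\sim XY$. From \eqref{eq:three},
\[
\mZ_{12}=PY+\cdots,\qquad \mZ_{13}=P+\cdots,\qquad \mZ_{23}=\zeta_2Y^{-1}+\cdots .
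\]
Therefore $\psi_1=\pi(g)$ has degree $0$, while
\[
\psi_2=(g-\zeta_3)\mZ_{12}=(g-\zeta_3)PY+\cdots,\qquad
\psi_3=(g-\zeta_2)\mZ_{13}+\mZ_{12}\mZ_{23}=gP+\cdots .
\]
The entries of $\mA^{\pm1}$ have degree $0$, and
\begin{equation}\label{eq:Ainv}
\mA^{-1}E_3=E_1,\qquad e_3\,\mA^{-1}E_1=E_1(hY-G)+E_2-E_3Y .
\end{equation}
Thus
\[
\psi\mA E_1=\psi_3\sim gXY,\qquad e_3\,\psi\mA^{-1}E_1=-\zeta_3PY+\cdots\sim XY^2 .
\]
We also record that $\mB^{-1}E_1=E_3g^{-1}$, and that the only entry of $\mB^{-1}$ of positive degree is
\begin{equation}\label{eq:Binv}
(\mB^{-1})_{32}=-\zeta_2^{-1}g^{-1}PY\sim w'.
\end{equation}

\subsection{Types \texorpdfstring{$\tilde E_7$ and $\tilde E_8$}{E7 and E8}}

Put hats on the matrices, entries and scalars of \eqref{eq:two} for the first step of $\rho$. Symbols without hats refer to the second step, of type $\tilde D_4$ or $\tilde E_6$. The entries of the first step become matrices through \eqref{eq:systems}; in particular $\hat g=\mZ$. We have
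\[
\hat\mZ=\begin{pmatrix}\mZ&\omega\\0&D\end{pmatrix},\qquad
\omega=\mZ(\hat h-\hat s\hat\kappa\hat\delta^{-1}),\qquad D=\hat c\hat\kappa\hat\delta^{-1}.
\]
The block $D$ is killed by a polynomial $f=x^2-f_1x+f_2$, respectively $f=x^3-f_1x^2+f_2x-f_3$, with invertible constant term. The second block row of $f(\hat\mZ)$ vanishes. The first is $(f(\mZ),\Omega)$, where respectively
\begin{equation}\label{eq:Omega}
\Omega=\mZ\omega-f_2\,\omega D^{-1},\qquad
\Omega=\mZ\omega D+f_3\,\omega D^{-1}+\mZ(\mZ-f_1)\omega .
\end{equation}
So all rows of $\pi(\hat\mZ)f(\hat\mZ)$ vanish except the first, which is $\hat\psi=(f(g)\psi,\ \psi\Omega)$. As before, it suffices to compute elements $\hat\psi FE_1$. Note that $\hat\psi\hat\mA E_1=(\psi\Omega)_1$.

\paragraph{The case $\tilde E_7$.}
Here $\hat h=\mB+K_2$, $\hat\nu=\mB K_2$ and $\hat\delta=K_3$. The degrees are bounded by
\[
\psi:\ (0,1),\qquad \hat h:\ \begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad \hat\delta^{\pm1}:\ \begin{pmatrix}1&2\\0&1\end{pmatrix},
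\]
and $\hat h_{21}\sim g^{-1}$. So $\psi\hat h$ has degrees at most $(1,1)$, with $(\psi\hat h)_1\sim gw$, and $\psi\hat\delta^{-1}$ has degrees at most $(1,2)$. In \eqref{eq:Omega}, the dominant term of $\psi\Omega$ is therefore a unit multiple of $g\psi\hat h\hat\delta$. This gives
\[
(\psi\Omega)_1\sim g^2wX,\qquad (\psi\Omega)_2\sim g^2wX^2Y^{-1}.
\]
The first formula is the first required word. For the second word, the first block column of $\hat\mA^2$ is $(-\hat\nu,\hat h)^T$, and $\psi\hat\nu E_1$ has degree at most $1$. Hence
\[
\hat\psi\hat\mA^2E_1=(\psi\Omega)_2\,\hat h_{21}+\cdots\sim g^2wXw .
\]

\paragraph{The case $\tilde E_8$.}
Here $\hat\nu=\mB$, $\hat h=\hat e_1-\mB^{-1}$ and $\hat\delta=\mA$. By \eqref{eq:Binv}, the row $\psi\mB^{-1}$ has degrees at most $(1,2,1)$, and its middle entry has leading word $gXYw'$. By \eqref{eq:Omega}, modulo terms of degree at most $1$,
\[
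\psi\Omega\equiv\epsilon_1g^2\,\psi\mB^{-1}\mA^{-1}+\epsilon_2\,g\,\psi\mB^{-1}\mA-g^2(g-f_1)\,\psi\mB^{-1},\qquad \epsilon_1,\epsilon_2\in\kk^*.
\]
The middle rows of $\mA^{-1}$ and $\mA$ are $(e_3^{-1},Y^{-1},0)$ and $(0,Y,1)$. Consequently
\[
(\psi\Omega)_1\sim g^3XYw',\qquad \deg(\psi\Omega)_2\leq2,\qquad (\psi\Omega)_3\sim g^2XYw'.
\]
The first formula is the first required word.

For the second, take $F=\hat\mA\hat\mZ\hat\mA$. Its first block column is $(-\hat\kappa\mB D,\ \omega+\hat hD)^T$. The upper block contributes terms of degree at most $2$ to $\hat\psi FE_1$. For the lower block, put $v=(\omega+\hat hD)E_1$. Modulo terms of degree at most $0$,
\[
v\equiv-\mZ E_3g^{-1}-\hat c\hat\kappa\,\mB^{-1}\mA^{-1}E_1 .
\]
By \eqref{eq:Ainv} and \eqref{eq:Binv}, we get $v_1\sim XYg^{-1}$, $\deg v_2\leq0$ and $v_3\sim w'$. So only two terms of $\psi\Omega v$ reach degree $3$. The term $(\psi\Omega)_1v_1$ has top bidegree $(3,4)$, and $(\psi\Omega)_3v_3$ has top bidegree $(3,5)$. Hence
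\[
\hat\psi FE_1\sim g^2XYw'^2,
\]
which completes the proof of Lemma~\ref{lem:words}.\qed

\end{document}
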